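\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hf}{\mathcal{H}^{\varphi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wid}{wid}

\begin{document}

\title[The contact set of the reflected stochastic heat equation]{Exact Hausdorff measure of the contact set for stochastic heat equations with reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u\geq 0$ solve the stochastic heat equation with reflection
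\[\partial_t u=\tfrac12\partial_x^2u+b+\sigma\dot W+\eta,\]
where $\dot W$ is a space-time white noise and the reflection measure $\eta$ is carried by the contact set $Z=\{u=0\}$. We prove that, wherever $\sigma\neq0$, the measure $\eta$ equals $|\sigma|$ times the restriction to $Z$ of the parabolic Hausdorff measure with gauge
\[\varphi(r)=\sqrt{2r^3\log\log(1/r)},\]
and that its support is the whole of $Z$. This is the counterpart for the Nualart--Pardoux equation of the theorem of Taylor, Wendel and Perkins on Brownian local time, including the value of the constant. The coefficient $\sigma$ may be any continuous adapted field.
\end{abstract}

\maketitle

\section{Introduction}

Let $I\subseteq\R$ be an open interval and let $W$ be a space-time white noise on $O=(0,\infty)\times I$, relative to a filtration $(\F_t)$ which satisfies the usual conditions. The stochastic heat equation with reflection is the obstacle problem
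\begin{equation}\label{eq}
\partial_t u=\tfrac12\partial_x^2u+b+\sigma\dot W+\eta,\qquad u\geq0,\quad \eta\geq 0,\quad \eta(\{u>0\})=0 .
\end{equation}
Its unknowns are a continuous function $u$ and a random measure $\eta$. It was introduced by Nualart and Pardoux \cite{NP92} for $\sigma=1$, and by Donati-Martin and Pardoux \cite{DP93} for $\sigma$ depending on $u$. It describes the fluctuations of an interface near a hard wall (see \cite{FO01}).

We answer two questions about the \emph{contact set}
\[Z=\{z\in O: u(z)=0\}.\]
What is its exact size? Can $\eta$ be reconstructed from it?

Size will be measured in the parabolic metric
\[\rho\big((t,x),(t',x')\big)=\max\{|t-t'|^{1/2},|x-x'|\}.\]
A \emph{box of size $r$} is a set $Q(z,r)=[t,t+r^2]\times[x,x+r]$, where $z=(t,x)$. It has diameter $r$ and area $r^3$, and every set of diameter $r$ lies in a box of size $r$. Put $\varphi(0)=0$ and
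\[\varphi(r)=\sqrt{2r^3\log\log(1/r)},\qquad 0<r\leq e^{-e}.\]
The corresponding Hausdorff measure, with no normalizing factor, is
\[\Hf(A)=\lim_{\eps\to0}\ \inf\Big\{\sum_i\varphi(\diam A_i): A\subseteq\bigcup_iA_i,\ \diam A_i\leq\eps\Big\}.\]
The \emph{upper density} of $\eta$ at $z$ is
\[\Theta(z)=\lim_{\eps\to0}\ \sup\Big\{\frac{\eta(Q)}{\varphi(r)}: Q\text{ is a box of size }r<\eps,\ z\in Q\Big\}.\]

For the one dimensional analogue of \eqref{eq}, reflected Brownian motion, both questions have classical answers. Taylor and Wendel \cite{TW66} showed that the local time is a constant multiple of a Hausdorff measure on the zero set. Perkins \cite{Per81} showed that the constant is $1$ for the gauge $\sqrt{2t\log\log(1/t)}$. These results rest on the regenerative structure of the zero set. For fractional Brownian motion see \cite{BM11}. For level sets of anisotropic Gaussian fields, such as solutions of the linear stochastic heat equation, Lee and Xiao \cite{LX23} prove a lower bound for the Hausdorff measure and ask for the exact gauge.

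For equation \eqref{eq} the closest results concern $\sigma=1$, $b=0$ and $I=(0,1)$ with Dirichlet conditions, where the law of the three dimensional Bessel bridge is invariant \cite{Zam01}. Zambotti proved that at $\eta$-typical times there is exactly one contact point \cite{Zam02}. He also proved that $\eta$ is a renormalized local time, obtained as a limit of $\frac34\eps^{-3}\one_{\{u\leq\eps\}}$ \cite{Zam04}. This representation uses the values of $u$ near $Z$. Dalang, Mueller and Zambotti \cite{DMZ06} proved that no time section of $Z$ has more than four points, and that three points occur with positive probability. An account of the theory is in \cite{Zam17}. To the best of our knowledge neither an exact gauge for $Z$ nor a description of $\eta$ in terms of $Z$ was known, even in this case.

We work under the following assumptions.

\begin{hyp}\label{hyp main}
The fields $u\geq0$ and $\sigma$ are adapted and continuous on $O$. The field $b$ is predictable, with paths in $L^2_{\rm loc}(O)$. The random Radon measure $\eta\geq0$ on $O$ satisfies $\eta(\{u>0\})=0$. For every $\psi\in C_c^\infty(O)$, almost surely,
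\[-\int u\,\big(\partial_t\psi+\tfrac12\partial_x^2\psi\big)\,dz=\int b\psi\,dz+\int\sigma\psi\,dW+\int\psi\,d\eta .\]
\end{hyp}

\noindent
No initial or boundary condition is imposed, and $u$ need not be a Markov process. In particular no invariant measure is available.

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp main} and let $O_*=\{z\in O:\sigma(z)\neq0\}$. Almost surely the following statements hold.
\begin{enumerate}
\item[(i)] For every Borel set $A\subseteq O_*$,
\[\eta(A)=\int_{A\cap Z}|\sigma|\,d\Hf .\]
\item[(ii)] $\Theta(z)=|\sigma(z)|$ for $\eta$-almost every $z\in O_*$.
\item[(iii)] $O_*\cap\supp\eta=O_*\cap Z$.
\end{enumerate}
\end{thm}

Thus for $\sigma=1$ the reflection measure is exactly the restriction of $\Hf$ to $Z$. In general every nonempty relatively open subset of $Z\cap O_*$ has positive and locally finite $\Hf$-measure, and so has $\rho$-dimension $3/2$. The restriction to $O_*$ is needed, as is shown by $u=\sigma=0$, $b=-1$ and $\eta=dz$.

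The gauge $\varphi$ is the one in the law of the iterated logarithm for the white noise mass of a box. So (ii) says that the largest force which the wall exerts on a small box matches, to first order, the largest force which the noise can exert on it.

Section \ref{prelim} fixes the notation and collects the estimates on the noise. Section \ref{determ} contains three deterministic tools. The first is a form of the Lewy--Stampacchia inequality \cite{LS70} which tolerates a rough perturbation; for stochastic versions in a variational setting see \cite{STVZ23}. The second is a growth estimate at contact points, which adapts the Harnack argument for the classical obstacle problem (see \cite{Caf98}). The third is the density theorem for Hausdorff measures. In Section \ref{count} we show that, on average, at most $Cr^{-3/2}$ boxes of a grid of size $r$ meet $Z$. This replaces the explicit invariant measure. In Section \ref{density} we bound $\Theta$ from above and from below and prove Theorem \ref{main}. The lower bound follows the covering scheme of \cite{TW66} and \cite{Tal95}, in which one looks for a favourable scale among many. Section \ref{examples} applies the theorem to the usual reflected equations.

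\section{Notations and preliminaries}\label{prelim}

We write $z=(t,x)$, $z'=(t',x')$, $L=\partial_t-\frac12\partial_x^2$, $L^*=-\partial_t-\frac12\partial_x^2$ and $\eta(\psi)=\int\psi\,d\eta$. The norm and the inner product of $L^2$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. For $\psi\in C_c^\infty(\R^2)$ we set $\psi_{z,r}(z')=\psi((t'-t)/r^2,(x'-x)/r)$. Then
\begin{equation}\label{scaling}
\|\psi_{z,r}\|=r^{3/2}\|\psi\|,\qquad \|L^*\psi_{z,r}\|_{L^1}=r\|L^*\psi\|_{L^1}.
\end{equation}

A \emph{subsolution} is a continuous function $f$ with $Lf\leq0$ in the sense of distributions. Supersolutions are defined by $Lf\geq0$. We use the following standard facts (see \cite[Chapters II and VI]{Lie96}; mollification reduces them to the smooth case).
\begin{itemize}
\item The comparison principle holds on rectangles, and nonnegative solutions of $Lf=0$ satisfy the parabolic Harnack inequality.
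\item A continuous $f\geq0$ which is a subsolution in $\{f>0\}$ is a subsolution.
\item On a compact subset of an open rectangle, a nonnegative subsolution is bounded by a constant times its mean over the rectangle. The constant is invariant under parabolic scaling.
\end{itemize}

Let $R=[0,1]^2$ and $R_\delta=[\delta,1-\delta]^2$. Let $P_t$ be the semigroup of $\frac12\partial_x^2$ on $(0,1)$ with Dirichlet conditions. Its kernel is
\[p_t(x,y)=\sum_{j\geq1}e^{-\pi^2j^2t/2}\phi_j(x)\phi_j(y),\qquad \phi_j(x)=\sqrt2\sin(j\pi x).\]
For $z\in R$ define $g_z\in L^2(R)$ by $g_z(s,y)=p_{t-s}(x,y)\one_{\{s<t\}}$. If $h\in L^2(R)$, the function $f(z)=\langle h,g_z\rangle$ is continuous and $Lf=h$. We denote by $\one_{a,a'}$ the indicator of the strip $(a,a']\times[0,1]$. Since $\|\one_{t-s,t}\,g_z\|^2=\int_0^sp_{2q}(x,x)\,dq$, there are $c,C>0$, depending only on $\delta$, such that
\begin{equation}\label{gnorm}
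cs^{1/4}\leq\|\one_{t-s,t}\,g_z\|\leq Cs^{1/4},\qquad z\in R_\delta,\ 0<s\leq\delta .
\end{equation}

For $T\subseteq L^2(R)$ let $\rad T=\sup_{g\in T}\|g\|$ and $\wid T=\E\sup_{g\in T}|\int g\,dW|$. Suprema of random variables are always taken over countable dense subsets. An orthogonal projection does not increase $\rad$, and by Jensen's inequality it does not increase $\wid$. For $z\in R$ and $0<r\leq1$ put
\[T(z,r)=\bigg\{\frac{g_{z'}-g_z}{r^{1/2}\,(1+\rho(z,z')^2/r^2)}: z'\in R\bigg\}.\]

\begin{pro}\label{kernel}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item[(a)] $\|g_z-g_{z'}\|^2\leq C\rho(z,z')$, and $\rad T(z,r)+\wid T(z,r)\leq C$.
\item[(b)] Let $0<\theta\leq1/2$. For each $k$ in a set of $m$ positive integers, let $f_k$ be an element of $\pm T(z,\theta^k)$ multiplied by the indicator of a strip. Then $\|\sum_kf_k\|^2\leq Cm$.
\end{enumerate}
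\end{pro}

\begin{proof}
Let $|g|_j$ be the $L^2(0,1)$ norm of $s\mapsto\int g(s,y)\phi_j(y)\,dy$, so that $\|g\|^2=\sum_j|g|_j^2$. For $g=g_z$ this function is $\phi_j(x)e^{-\pi^2j^2(t-s)/2}\one_{\{s<t\}}$. Its norm is at most $\sqrt2/(\pi j)$. Replacing $x$ by $x'$ changes it by at most $\sqrt2|x-x'|$ in norm, and replacing $t$ by $t'$ changes it by at most $\sqrt{3|t-t'|}$. Hence
\begin{equation}\label{modes}
|g_z-g_{z'}|_j\leq4\min\{\rho(z,z'),1/j\}.
\end{equation}
Summing the squares gives the first assertion and the bound on the radius. A $\rho$-ball of radius $\ell$ is covered by $C\eps^{-3}$ balls of radius $\eps\ell$. So Dudley's entropy bound gives $\wid\{g_{z'}-g_z:\rho(z,z')\leq\ell\}\leq C\ell^{1/2}$. Splitting $R$ into dyadic annuli around $z$ we get $\wid T(z,r)\leq C\sum_{i\geq0}2^{i/2}4^{-i}$.

For (b) let $\omega(y)=\min\{y^{1/2},y^{-1/2}\}$. Multiplication by the indicator of a strip does not increase $|\cdot|_j$. So \eqref{modes} gives $|f_k|_j\leq4j^{-1/2}\omega(j\theta^k)$. The sums $\sum_k\omega(j\theta^k)$ and $\sum_jj^{-1}\omega(j\theta^k)$ are bounded by an absolute constant. Therefore
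\[\Big\|\sum_kf_k\Big\|^2\leq16\sum_j\frac1j\Big(\sum_k\omega(j\theta^k)\Big)^2\leq C\sum_k\sum_j\frac{\omega(j\theta^k)}{j}\leq Cm.\qedhere\]
\end{proof}

In the rest of this section $W$ is an $(\F_t)$-white noise on $R$, and $\sigma$ is a predictable field on $R$ such that
\begin{equation}\label{elliptic}
0<\sigma_-\leq\sigma\leq\sigma_+
\end{equation}
for two constants $\sigma_\pm$. For $g\in L^2(R)$ let $\xi(g)=\int g\sigma\,dW$ (see \cite{Wal86}). If $g$ vanishes up to time $a$, the exponential martingale inequality gives
\begin{equation}\label{subg}
\PP\big(\xi(g)>s\sigma_+\|g\|\ \big|\ \F_a\big)\leq e^{-s^2/2},\qquad s\geq0 .
\end{equation}
By \eqref{subg}, Proposition \ref{kernel} and Kolmogorov's criterion, $z\mapsto\xi(\Pi g_z)$ has a continuous version for every bounded operator $\Pi$. We always use this version. In particular
\[V(z)=\xi(g_z)\]
is continuous, vanishes for $x\in\{0,1\}$, and satisfies $\int VL^*\psi\,dz=\xi(\psi)$ for $\psi\in C_c^\infty((0,1)^2)$.

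The next statement is Talagrand's comparison theorem for processes with subgaussian increments. It combines the generic chaining tail bound with the majorizing measure theorem (see \cite[Theorems 2.2.27 and 2.4.1]{Tal14} or \cite[Sections 8.5 and 8.6]{Ver18}). By \eqref{subg} it applies to $\xi$ on $T\cup\{0\}$, under $\PP(\,\cdot\mid A)$ for every non-null $A\in\F_a$.

\begin{thm}\label{talagrand}
There is an absolute constant $C$ such that, if all elements of $T\subseteq L^2(R)$ vanish up to time $a$, then
\[\PP\Big(\sup_{g\in T}|\xi(g)|>C\sigma_+(\wid T+s\rad T)\ \Big|\ \F_a\Big)\leq2e^{-s^2},\qquad s\geq0 .\]
\end{thm}

Lower bounds for probabilities will come from a shift of the noise.

\begin{pro}\label{shift}
Let $e\in L^2(R)$ vanish up to time $a$, with $\|e\|=1$, and let $\lambda\geq0$. Put
\[\tilde\xi(g)=\xi(g)+\lambda\langle\sigma e,g\rangle .\]
There is a probability $\QQ$, equivalent to $\PP$, under which $\tilde\xi$ satisfies \eqref{subg} and Theorem \ref{talagrand}. Moreover, for every event $G$,
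\[\QQ(G\mid\F_a)\geq\tfrac34\quad\text{implies}\quad\PP(G\mid\F_a)\geq\tfrac14e^{-\lambda^2/2}.\]
\end{pro}

\begin{proof}
Let $d\QQ/d\PP=\exp(-\lambda\int e\,dW-\lambda^2/2)$, so that $\QQ=\PP$ on $\F_a$. By Girsanov's theorem $d\tilde W=dW+\lambda e\,dz$ is an $(\F_t)$-white noise under $\QQ$, and $\tilde\xi(g)=\int g\sigma\,d\tilde W$. The event $\{\int e\,d\tilde W\geq0\}$ has conditional $\QQ$-probability $1/2$. On this event $d\PP/d\QQ=\exp(\lambda\int e\,d\tilde W-\lambda^2/2)\geq e^{-\lambda^2/2}$. Its intersection with $G$ has conditional $\QQ$-probability at least $1/4$.
\end{proof}

\section{Deterministic results}\label{determ}

The Lewy--Stampacchia inequality bounds the reaction of an obstacle by the negative part of the forcing term. We need a version with an error term. Note that no upper bound on $w$ is assumed away from the support of $\eta$.

\begin{pro}\label{LS}
Let $D\subseteq\R^2$ be open and let $Lw=h+\eta$ in $D$, where $w$ is continuous, $h\in L^2(D)$ and $\eta\geq0$ is a Radon measure. Assume that $w\geq-\mu$ in $D$ and $w\leq\mu$ on $\supp\eta$, for some $\mu\geq0$. Then for every nonnegative $\psi\in C_c^\infty(D)$
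\[\eta(\psi)\leq\int\psi\,h^-\,dz+\mu\|L^*\psi\|_{L^1}.\]
\end{pro}

\begin{proof}
Fix $\eps>0$. Let $\Phi$ be smooth, concave and nondecreasing, with $\Phi(y)=y$ for $y\leq\mu+\eps$ and $\Phi\leq\mu+2\eps$. A subscript $n$ denotes convolution with a nonnegative mollifier of radius $1/n$. For large $n$, by uniform continuity, $w_n\leq\mu+\eps$ at every point of $\supp\psi$ where $\eta_n>0$. Since $0\leq\Phi'\leq1$ and $\Phi''\leq0$, on $\supp\psi$ we have
\[L\Phi(w_n)=\Phi'(w_n)(h_n+\eta_n)-\tfrac12\Phi''(w_n)(\partial_xw_n)^2\geq\eta_n-(h^-)_n .\]
Multiply by $\psi$, integrate by parts and use $|\Phi(w_n)|\leq\mu+2\eps$. Then let $n\to\infty$ and $\eps\to0$.
\end{proof}

The Harnack argument controls a solution only in the past of a contact point. A barrier carries the bound into the future.

\begin{pro}\label{growth}
Let $z_0=(t_0,x_0)\in R_\delta$, $t_0\leq t_1\leq1$, $0<r\leq\delta/4$ and $\mu\geq0$. Let $u,v$ be continuous on $D=[0,t_1]\times[0,1]$, with $0\leq u\leq K$, $u(z_0)=0$ and
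\[|v(z)|\leq\mu\big(1+\rho(z,z_0)^2/r^2\big),\qquad z\in D.\]
Assume that, in the interior of $D$, the function $w=u-v$ is a subsolution in $\{u>0\}$ and a supersolution in $\{t<t_0\}$. Then
\[u(z)\leq C(\mu+Kr^2)\qquad\text{for }z\in D\text{ with }\rho(z,z_0)\leq r,\]
where $C$ depends only on $\delta$.
\end{pro}

\begin{proof}
Translate $z_0$ to the origin. Write $\rho=\rho(z,0)$ and $d=\delta/4$. We first show that, for an absolute constant $C_1$,
\begin{equation}\label{past}
w(z)\leq C_1\mu(1+\rho^2/r^2)\qquad\text{if }-d^2\leq t\leq0\text{ and }x^2+4t\leq0 .
\end{equation}
At the origin this is clear. Otherwise let $t=-\ell^2$, so that $|x|\leq2\ell$ and $\ell\leq\rho$. The rectangle $B=[-4\ell^2,0]\times[-4\ell,4\ell]$ lies in $D$, and
\[\mu_B:=\max_B|v|\leq\mu(1+16\ell^2/r^2).\]
The function $w+\mu_B$ is a nonnegative supersolution in $B$, and it is at most $2\mu_B$ at the origin. Comparison with the Dirichlet heat flow on $(-4\ell,4\ell)$ gives
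\[2\mu_B\geq\frac c\ell\int_{-3\ell}^{3\ell}(w+\mu_B)(s,y)\,dy,\qquad-4\ell^2\leq s\leq-\ell^2/2 .\]
So the mean of $(w-\mu_B)^+$ over $[-4\ell^2,-\ell^2/2]\times[-3\ell,3\ell]$ is at most $C\mu_B$. This function is a subsolution in $B$, because $w>\mu_B$ implies $u>0$. Hence $(w-\mu_B)^+(z)\leq C\mu_B$, and \eqref{past} follows.

Now let $B'=[-d^2,t_1-t_0]\times[-2d,2d]$ and $B''=B'\cap\{x^2+4t\geq0\}$. The function $k(z)=r^2+x^2+t$ satisfies $Lk=0$, and $k\geq\frac34(r^2+\rho^2)$ on $B''$. Put
\[\Lambda=\frac43\Big(\frac{(C_1+1)\mu}{r^2}+\frac{K}{4d^2}\Big).\]
Define $f=(w-\Lambda k)^+$ on $B''$ and $f=0$ on $B'\setminus B''$. By \eqref{past}, $f$ vanishes on the parabola $x^2+4t=0$, so it is continuous. It vanishes on the bottom of $B'$. It also vanishes on the lateral sides, where $\rho\geq2d$ and $w\leq K+|v|$. Where $f>0$ we have $w>|v|$, hence $u>0$. Thus $f$ is a subsolution, and $f=0$ by comparison.

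If $\rho\leq r$, then either \eqref{past} applies or $w\leq\Lambda k\leq3\Lambda r^2$. Since $u\leq w+2\mu$ at such points, the proof is complete.
\end{proof}

Finally we need the density theorem with sharp constants (see \cite{RT61} and \cite[2.10.17, 2.10.18]{Fed69}). We include the short argument. The supremum in the definition of $\Theta$ is unchanged if we require $z$ to be interior to $Q$. It is therefore lower semicontinuous in $z$, and $\Theta$ is a Borel function.

\begin{pro}\label{RT}
Let $\eta$ be a finite Borel measure on $\R^2$, let $A$ be a Borel set and let $\gamma>0$.
\begin{enumerate}
\item[(a)] If $\Theta\leq\gamma$ on $A$, then $\eta(A)\leq\gamma\Hf(A)$.
\item[(b)] If $\Theta\geq\gamma$ on $A$, then $\eta(A)\geq\gamma\Hf(A)$.
\end{enumerate}
\end{pro}

\begin{proof}
(a) Fix $\gamma'>\gamma$. Let $A_n$ be the set of $z\in A$ such that $\eta(Q)\leq\gamma'\varphi(r)$ for all boxes $Q\ni z$ of size $r<1/n$. A set of diameter $r<1/n$ which meets $A_n$ has outer $\eta$-measure at most $\gamma'\varphi(r)$. So $\eta(A_n)\leq\gamma'\Hf(A)$. The sets $A_n$ increase to $A$.

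(b) Fix $\gamma'\in(0,\gamma)$, a small $\eps>0$ and an open set $D\supseteq A$. The boxes $Q\subseteq D$ of size $r<\eps$ with $\eta(Q)>\gamma'\varphi(r)$ cover $A$ finely. By Vitali's lemma \cite[2.8.6]{Fed69} we can select disjoint ones $Q_i$, of sizes $r_i$, and sets $\hat Q_i$ of diameter at most $5r_i$, such that
\[A\subseteq\bigcup_{i\leq n}Q_i\cup\bigcup_{i>n}\hat Q_i\qquad\text{for every }n.\]
We have $\sum_i\varphi(r_i)\leq\eta(D)/\gamma'$ and $\varphi(5r)\leq5^{3/2}\varphi(r)$. Letting $n\to\infty$ and then $\eps\to0$ gives $\Hf(A)\leq\eta(D)/\gamma'$. We conclude by the outer regularity of $\eta$.
\end{proof}

\section{The number of contact boxes}\label{count}

Until Subsection \ref{general} we work with the following localized form of Hypothesis \ref{hyp main}.

\begin{hyp}\label{hyp loc}
$W$ is a white noise on $R$ and $\sigma$ is a predictable field satisfying \eqref{elliptic}. The field $u\geq0$ is continuous and adapted on $R$, and $\eta\geq 0$ is a finite random measure on $R$ carried by $Z=\{u=0\}$. There are a constant $K$ and a stopping time $\tau\leq1$ such that, almost surely, $u\leq K$ on $[0,\tau)\times[0,1]$ and
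\[L(u-V)=\eta\qquad\text{in }(0,\tau)\times(0,1).\]
\end{hyp}

We put $\Omega_0=\{\tau=1\}$ and fix $\delta\in(0,1/6)$. From now on the constants $c,C$ may depend on $\sigma_\pm$, $K$ and $\delta$.

For $0\leq a\leq t$ define
\[Y^a(z)=P_{t-a}u(a,\cdot)(x),\qquad V^a(z)=V(z)-P_{t-a}V(a,\cdot)(x)=\xi(\one_{a,1}g_z).\]
The field $Y^a$ is nonnegative and $\F_a$-measurable. Up to time $\tau$ the function $u-V$ is a supersolution which is nonnegative for $x\in\{0,1\}$. By comparison,
\begin{equation}\label{lower}
u(z)\geq Y^a(z)+V^a(z)\qquad\text{if }a\leq t\leq\tau .
\end{equation}
Write \eqref{lower} at a time $a'$ with $a<a'\leq t$ and apply $P_{t-a'}$. We obtain
\begin{equation}\label{lower2}
Y^{a'}(z)\geq Y^a(z)+\xi(\one_{a,a'}g_z)\qquad\text{on }\{\tau\geq a'\}.
\end{equation}

\begin{pro}\label{occupation}
For $0<s\leq\delta$ and $y>0$ let
\[q(s,y)=\int_{R_\delta}\PP\big(\tau>t-s,\ Y^{t-s}(z)\leq y\big)\,dz .\]
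Then $q(s,y)\leq Cy^3$ whenever $y\geq s^{1/4}$.
\end{pro}

\begin{proof}
\emph{Step 1.} We show that for every $M\geq1$ there is $C_M$ such that
\begin{equation}\label{step1}
q(s,Ms^{1/4})\leq C_Ms^{3/4},\qquad0<s\leq\delta .
\end{equation}
For $t\geq s$ write $Y=Y^{t-s}(z)$ and $X=V^{t-s}(z)$. We have $(Y+X)^-+X=(Y+X)^+-Y$. This quantity is always at most $X^+\leq2\max_R|V|$. If $\tau>t$ it is at most $u(z)-Y$, by \eqref{lower} and $u\geq0$. Since $\E[X\mid\F_{t-s}]=0$, we get
\[\E\big[\one_{\{\tau>t-s\}}(Y+X)^-\big]\leq\E\big[\one_{\{\tau>t\}}(u(z)-Y)\big]+2\E\big[\one_{\{t-s<\tau\leq t\}}\max_R|V|\big].\]
Integrate over $(s,1)\times(0,1)$ against $\sin(\pi x)\,dz$. The last term contributes at most $Cs$, because $\E\max_R|V|\leq C$ by Theorem \ref{talagrand}. For the other term let $\bar u(t)=\int_0^1u(t,x)\sin(\pi x)\,dx$, which lies in $[0,K]$ for $t<\tau$. If $\tau>s$, then
\[\int_s^\tau\!\!\int_0^1(u-Y)\sin(\pi x)\,dx\,dt=\int_s^\tau\big(\bar u(t)-e^{-\pi^2s/2}\bar u(t-s)\big)dt\leq\Big(1+\frac{\pi^2}2\Big)Ks .\]
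Therefore
\begin{equation}\label{negpart}
\int_{R_\delta}\E\big[\one_{\{\tau>t-s\}}(Y+X)^-\big]\,dz\leq Cs .
\end{equation}

Let $z\in R_\delta$ and $g=\one_{t-s,t}\,g_z$. Apply Proposition \ref{shift} with $a=t-s$, $e=g/\|g\|$ and $G=\{\tilde\xi(e)\leq2\sigma_+\}$. On $G$ we have $X\leq\|g\|(2\sigma_+-\lambda\sigma_-)$. By \eqref{gnorm}, a large $\lambda$ depending on $M$ gives
\[\PP\big(X\leq-(M+1)s^{1/4}\ \big|\ \F_{t-s}\big)\geq c_M>0 .\]
So the left hand side of \eqref{negpart} is at least $c_Ms^{1/4}q(s,Ms^{1/4})$. This proves \eqref{step1}.

\emph{Step 2.} We may assume $4y^4\leq\delta$, since $q\leq1$. Put $s_0=s$ and $s_j=4^jy^4$ for $j\geq1$. Let $n\geq1$ be the largest index with $s_n\leq\delta$. Fix $z\in R_\delta$. Let $A_0$ be the sure event, and for $1\leq j\leq n$ set
\[X_j=\xi(\one_{t-s_j,t-s}\,g_z),\qquad A_j=\{X_i<-Ms_i^{1/4}\text{ for }i=1,\dots,j\}.\]
On $A_j$ we have $\xi(f_j)<-Mj$, where $f_j=\sum_{i=1}^js_i^{-1/4}\one_{t-s_i,t-s}\,g_z$. On the strip between the times $t-s_l$ and $t-s_{l-1}$ we have $0\leq f_j\leq4s_l^{-1/4}g_z$. So $\|f_j\|^2\leq Cj$ by \eqref{gnorm}. By \eqref{subg} we can fix $M$ so large that
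\[\PP(A_j\mid\F_{t-s_j})\leq4^{-j},\qquad0\leq j\leq n .\]

Suppose that $\tau>t-s$ and $Y^{t-s}(z)\leq y$, and that $A_n$ fails. Let $j$ be the first index for which $A_j$ fails. Then $A_{j-1}$ holds and, by \eqref{lower2},
\[\tau>t-s_j,\qquad Y^{t-s_j}(z)\leq y-X_j\leq(M+1)s_j^{1/4}.\]
The event $\{\tau>t-s_j,\ Y^{t-s_j}(z)\leq(M+1)s_j^{1/4}\}$ belongs to $\F_{t-s_j}\subseteq\F_{t-s_{j-1}}$. Conditioning, integrating in $z$ and using \eqref{step1}, we find
\[q(s,y)\leq4^{-n}+\sum_{j=1}^n4^{1-j}q\big(s_j,(M+1)s_j^{1/4}\big)\leq\frac{4y^4}{\delta}+Cy^3\sum_{j\geq1}4^{-j}2^{3j/2}\leq Cy^3.\qedhere\]
\end{proof}

For $z\in R_{2\delta}$ and $0<r\leq\delta/5$ let
\[B(z,r)=[t-2r^2,t+2r^2]\times[x-2r,x+2r]\subseteq R_\delta,\]
and let $E(z,r)$ be the event that $u(z')=0$ for some $z'\in B(z,r)$ with $t'\leq\tau$. The small power $\kappa$ in the next statement will let us use H\"older's inequality without losing the sharp constant.

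\begin{pro}\label{hit}
Let $\kappa,\eps\in(0,1]$. For every $r\leq\delta/5$ there is a deterministic translate $\Gamma$ of the lattice $\eps r^2\Z\times\eps r\Z$ such that
\[\sum_{z\in\Gamma\cap R_{2\delta}}\E\Big[\PP\big(E(z,r)\mid\F_{t-5r^2}\big)^\kappa\Big]\leq C_{\kappa,\eps}\,r^{-3/2}.\]
\end{pro}

\begin{proof}
Let $a=t-5r^2$ and $J(z)=r^{-1/2}Y^a(t-4r^2,x)$. By the Harnack inequality, $Y^a\geq cr^{1/2}J(z)$ on $B(z,r)$. By \eqref{lower}, on $E(z,r)$ we have $\tau>a$ and
\[r^{-1/2}\max_{B(z,r)}|V^a|\geq cJ(z).\]
Since $\one_{a,1}g_{(a,x)}=0$, the left hand side is at most $8\sup\{|\xi(\one_{a,1}g)|:g\in T((a,x),r)\}$. The variable $J(z)$ is $\F_a$-measurable. So Proposition \ref{kernel} and Theorem \ref{talagrand} give
\[\PP(E(z,r)\mid\F_a)\leq C\one_{\{\tau>a\}}e^{-cJ(z)^2}.\]
Let $F(z)=\E[\one_{\{\tau>a\}}e^{-c\kappa J(z)^2}]$. By Proposition \ref{occupation},
\[\int_{R_{2\delta}}F\,dz\leq\sum_{n\geq1}e^{-c\kappa(n-1)^2}q(r^2,nr^{1/2})\leq C_\kappa r^{3/2}.\]
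The average of $\sum_{z\in\Gamma\cap R_{2\delta}}F(z)$ over all translates $\Gamma$ is $\eps^{-2}r^{-3}\int_{R_{2\delta}}F\,dz$. We take a translate for which the sum does not exceed its average.
\end{proof}

\section{The upper density of the reflection measure}\label{density}

In the first two subsections we assume Hypothesis \ref{hyp loc} and show that $\Theta$ lies between $\sigma_-$ and $\sigma_+$. In the third we deduce Theorem \ref{main}.

\subsection{The bound from above}

\begin{pro}\label{upper}
Almost surely on $\Omega_0$, we have $\Theta\leq\sigma_+$ at $\eta$-almost every point of $R_{3\delta}$.
\end{pro}

\begin{proof}
Fix $\eps\in(0,1/10)$. Choose $\psi\in C_c^\infty((-\eps,1+2\eps)^2)$ with $0\leq\psi\leq1$ and $\psi=1$ on $[0,1+\eps]^2$. Then $\|\psi\|\leq1+3\eps$.

\emph{Step 1: one box.} Let $z\in R_{2\delta}$, $r\leq\delta/5$, $a=t-5r^2$ and $B=B(z,r)$. Let $\vartheta\in(0,1)$, to be chosen in terms of $\eps$. Take a $\vartheta^2r$-net $\{z_i\}$ of $B$ with at most $C\vartheta^{-6}$ points. Let $\mathcal E$ be the span of the functions $\one_{a,1}g_{z_i}$, let $\{e_i\}$ be an orthonormal basis of $\mathcal E$, and let $\Pi$ be the orthogonal projection onto $\mathcal E$. For $z'\in B$ set
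\[h=\sum_i\xi(e_i)e_i,\qquad v(z')=V^a(z')-\langle h,g_{z'}\rangle=\xi\big((1-\Pi)\one_{a,1}g_{z'}\big).\]
On $\Omega_0$ we have $L(u-v)=h+\eta$ in the interior of $B$. Apply Proposition \ref{LS} to $w=u-v$, with $\mu=\max_B|v|$. By \eqref{scaling} and the Cauchy--Schwarz inequality,
\begin{equation}\label{U}
r^{-3/2}\eta(\psi_{z,r})\leq U:=(1+3\eps)\|h\|+\|L^*\psi\|_{L^1}\,r^{-1/2}\max_B|v|\qquad\text{on }\Omega_0 .
\end{equation}

If $\mathcal N$ is an $\eps$-net of the unit sphere of $\mathcal E$, then $\|h\|\leq(1-\eps)^{-1}\max_{e\in\mathcal N}\xi(e)$. The cardinality of $\mathcal N$ can be bounded in terms of $\eps$ and $\vartheta$. So \eqref{subg} gives
\[\PP\big(\|h\|>(1-\eps)^{-1}\sigma_+s\ \big|\ \F_a\big)\leq C_{\eps,\vartheta}\,e^{-s^2/2}.\]
By Proposition \ref{kernel}, the set $\{r^{-1/2}(1-\Pi)\one_{a,1}g_{z'}:z'\in B\}$ has width at most $C$ and radius at most $C\vartheta$. So Theorem \ref{talagrand} gives
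\[\PP\big(r^{-1/2}\max_B|v|>C_2(1+\vartheta s)\ \big|\ \F_a\big)\leq2e^{-s^2},\]
with $C_2$ independent of $\eps$ and $\vartheta$. Choose $\vartheta$ so that $C_2\vartheta\|L^*\psi\|_{L^1}\leq\eps\sigma_+$. Then
\[\PP\Big(U>\frac{1+4\eps}{1-\eps}\,\sigma_+s+C_\eps\ \Big|\ \F_a\Big)\leq C_\eps e^{-s^2/2},\qquad s\geq0 .\]
Let $\beta=(1+6\eps)\sigma_+$, which is strictly larger than the coefficient of $s$. There is then $p>1$, depending only on $\eps$, such that
\[\E\big[(Ue^{U^2/2\beta^2})^p\ \big|\ \F_a\big]\leq C_\eps .\]
On $\Omega_0$, the inequality $\eta(\psi_{z,r})>0$ implies $E(z,r)$. By \eqref{U} and the conditional H\"older inequality, for every $\lambda>0$,
\begin{equation}\label{tail}
\begin{split}
\E\big[\one_{\Omega_0}\,\eta(\psi_{z,r})\one_{\{\eta(\psi_{z,r})>\lambda r^{3/2}\}}\big]
&\leq r^{3/2}e^{-\lambda^2/2\beta^2}\,\E\big[Ue^{U^2/2\beta^2}\one_{E(z,r)}\big]\\
&\leq C_\eps r^{3/2}e^{-\lambda^2/2\beta^2}\,\E\big[\PP(E(z,r)\mid\F_a)^{1-1/p}\big].
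\end{split}
\end{equation}

\emph{Step 2: all boxes.} Let $r_k=(1+\eps)^{-k}$, for $k$ large. Let $\Gamma_k$ be the lattice of Proposition \ref{hit} for $r=r_k$ and $\kappa=1-1/p$. Let $D_k$ be the union of the sets $\{\psi_{z,r_k}=1\}$ over those $z\in\Gamma_k\cap R_{2\delta}$ for which
\[\eta(\psi_{z,r_k})>(1+\eps)\beta\,\varphi(r_k).\]
Sum \eqref{tail} over the lattice, with $\lambda=(1+\eps)\beta\sqrt{2\log\log(1/r_k)}$. The powers of $r_k$ cancel, and
\[\E[\one_{\Omega_0}\eta(D_k)]\leq C_\eps\big(\log(1/r_k)\big)^{-(1+\eps)^2}.\]
This is summable in $k$. Hence, almost surely on $\Omega_0$, $\eta$-almost every $z_0\in R_{3\delta}$ belongs to only finitely many $D_k$.

Take such a point and a box $Q\ni z_0$ of size $r\in(r_{k+1},r_k]$, with $k$ large. There is $z\in\Gamma_k\cap R_{2\delta}$ with $\psi_{z,r_k}=1$ on $Q$. Since $z_0\notin D_k$,
\[\eta(Q)\leq(1+\eps)\beta\,\varphi(r_k)\leq(1+\eps)^{5/2}(1+6\eps)\sigma_+\varphi(r).\]
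It remains to let $\eps\to0$ along a sequence.
\end{proof}

\subsection{The bound from below}

Here the exceptional points must be negligible for $\Hf$, and not only for $\eta$.

Fix $\gamma\in(0,\sigma_-)$. Choose $\alpha\in(0,1)$ and $\psi\in C_c^\infty((0,1)^2)$ such that
\begin{equation}\label{choice}
0\leq\psi\leq1,\qquad\alpha\sigma_-\|\psi\|>\gamma .
\end{equation}
Choose $\theta\in(0,1/2]$ with $\supp\psi\subseteq(\theta^2,1)\times(0,1)$, and put $r_k=\theta^k$. In this subsection constants may also depend on these choices. For $z\in R_{2\delta}$ and $m$ large, we call the box $Q(z,r_{2m})$ \emph{light} if it meets $Z$ and
\[\eta(Q(z,r_k))<\gamma\varphi(r_k)\qquad\text{for all }m\leq k<2m .\]

\begin{pro}\label{light}
There are $m_0$ and $c>0$ such that, for $m\geq m_0$, $z=(t,x)\in R_{2\delta}$ and $A\in\F_{t+r_{2m}^2}$,
\[\PP\big(\Omega_0\cap A\cap\{Q(z,r_{2m})\text{ is light}\}\big)\leq2r_{2m}^4+\exp(-cm^{1-\alpha^2})\,\PP(A).\]
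\end{pro}

\begin{proof}
Let $t_k=t+r_k^2$. For $m\leq k<2m$ put
\[\psi_k=\psi_{z,r_k},\qquad e_k=\psi_k/\|\psi_k\|,\qquad\lambda_k=\alpha\sqrt{2\log\log(1/r_k)}.\]
The function $e_k\geq0$ is supported between the times $t_{k+1}$ and $t_k$. Let $\tilde\xi_k$ be the shifted noise of Proposition \ref{shift} for $e_k$ and $\lambda_k$. Define
\[N_k=\sup_{g\in T(z,r_k)}|\xi(\one_{0,t_{k+1}}g)|,\qquad\tilde N_k=\sup_{g\in T(z,r_k)}|\tilde\xi_k(\one_{t_{k+1},t_k}g)| .\]
For a constant $M$ consider the events
\[F_k=\{N_k\leq M\}\in\F_{t_{k+1}},\qquad G_k=\{\tilde N_k\leq M\}\in\F_{t_k}.\]

\emph{Step 1: the choice of $M$.} By Proposition \ref{kernel}(a), Theorem \ref{talagrand} and Proposition \ref{shift}, for $M$ large we have
\begin{equation}\label{Gk}
\PP(G_k\mid\F_{t_{k+1}})\geq\tfrac14\big(\log(1/r_k)\big)^{-\alpha^2}\geq\pi_m:=\tfrac14\big(2m\log(1/\theta)\big)^{-\alpha^2}.
\end{equation}
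The sum $\sum_kN_k$ is the supremum of $\xi$ over the functions $\sum_k\pm\one_{0,t_{k+1}}f_k$ with $f_k\in T(z,r_k)$. By Proposition \ref{kernel} this set has width at most $Cm$ and radius at most $C\sqrt m$. Apply Theorem \ref{talagrand} with $s^2=8m\log(1/\theta)$. For $M$ large, independently of $m$ and $z$, we get $\PP(\sum_kN_k>Mm/2)\leq2r_{2m}^4$. Hence
\begin{equation}\label{Fk}
\PP(\text{fewer than $m/2$ of the events $F_k$ occur})\leq2r_{2m}^4 .
\end{equation}
We fix $M$ so that \eqref{Gk} and \eqref{Fk} both hold.

\emph{Step 2: on $\Omega_0\cap F_k\cap G_k$ the box is not light.} Suppose that this event occurs and that $z_0\in Z\cap Q(z,r_{2m})$. On $[0,t_k]\times[0,1]$ let
\begin{align*}
v(z')&=V(z')-V(z)+\lambda_k\langle\sigma e_k,g_{z'}\rangle\\
&=\xi\big(\one_{0,t_{k+1}}(g_{z'}-g_z)\big)+\tilde\xi_k\big(\one_{t_{k+1},t_k}(g_{z'}-g_z)\big).
\end{align*}
By the second expression and $\rho(z,z_0)\leq r_k$,
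\[|v(z')|\leq2Mr_k^{1/2}\big(1+\rho(z',z)^2/r_k^2\big)\leq6Mr_k^{1/2}\big(1+\rho(z',z_0)^2/r_k^2\big).\]
By the first expression,
\begin{equation}\label{pushed}
L(u-v)=\eta-\lambda_k\sigma e_k .
\end{equation}
So $u-v$ is a subsolution in $\{u>0\}$. It is a supersolution before time $t_{k+1}$, and the time of $z_0$ is at most $t_{2m}\leq t_{k+1}$. Proposition \ref{growth} therefore gives $u\leq Cr_k^{1/2}$ on $Q(z,r_k)$. Thus $|u-v|\leq Cr_k^{1/2}$ on this box. Testing \eqref{pushed} with $\psi_k$ and using \eqref{scaling}, we obtain
\begin{align*}
\eta(Q(z,r_k))\geq\eta(\psi_k)&=\lambda_k\langle\sigma e_k,\psi_k\rangle+\int(u-v)L^*\psi_k\,dz'\\
&\geq\alpha\sigma_-\|\psi\|\,\varphi(r_k)-Cr_k^{3/2}.
\end{align*}
By \eqref{choice} this exceeds $\gamma\varphi(r_k)$ if $m_0$ is large.

\emph{Step 3: successive trials.} Let
\[\zeta_k=\one_{F_k^c}+(1-\pi_m)^{-1}\one_{F_k\setminus G_k}.\]
This variable is $\F_{t_k}$-measurable, and $\E[\zeta_k\mid\F_{t_{k+1}}]\leq1$ by \eqref{Gk}. Conditioning successively on $\F_{t_{m+1}},\dots,\F_{t_{2m}}$ gives $\E[\one_A\prod_k\zeta_k]\leq\PP(A)$.

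If $\Omega_0$ occurs and the box is light, then no $F_k\cap G_k$ occurs, by Step 2. If in addition at least $m/2$ of the $F_k$ occur, then $\prod_k\zeta_k\geq(1-\pi_m)^{-m/2}\geq e^{m\pi_m/2}$. Markov's inequality and \eqref{Fk} complete the proof.
\end{proof}

\begin{pro}\label{lowerdens}
Almost surely on $\Omega_0$, we have $\Theta\geq\sigma_-$ at $\Hf$-almost every point of $Z\cap R_{3\delta}$. Moreover every point of $Z$ in the interior of $R_{3\delta}$ belongs to $\supp\eta$.
\end{pro}

\begin{proof}
Let $\Gamma_m$ be the lattice of Proposition \ref{hit} for $r=r_{2m}$ and $\kappa=\eps=1$. Let $\mathcal Q_m$ be the family of boxes $Q(z,r_{2m})$ with $z\in\Gamma_m\cap R_{2\delta}$. For large $m$ it covers $R_{3\delta}$, and it has at most $r_{2m}^{-3}$ elements. Let $n_m$ be the number of light boxes in $\mathcal Q_m$. Apply Proposition \ref{light} with
\[A=\{\tau>t+r_{2m}^2,\ Z\cap Q(z,r_{2m})\neq\emptyset\}\subseteq E(z,r_{2m}),\]
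and sum over $z$. Since $\varphi(r_{2m})\leq Cr_{2m}^{3/2}\sqrt{\log m}$, Proposition \ref{hit} gives
\[\E[\one_{\Omega_0}n_m]\,\varphi(r_{2m})\leq C\sqrt{\log m}\,\big(r_{2m}^{5/2}+\exp(-cm^{1-\alpha^2})\big).\]
So $\sum_mn_m\varphi(r_{2m})<\infty$ almost surely on $\Omega_0$.

Let $z_0\in Z\cap R_{3\delta}$ satisfy $\Theta(z_0)<\gamma$. For all large $m$, a box of $\mathcal Q_m$ which contains $z_0$ is light, because $Q(z,r_{2m})\subseteq Q(z,r_k)$ for $k<2m$. For every $m'$ the set of these points is therefore covered by the light boxes of the families $\mathcal Q_m$ with $m\geq m'$. It follows that this set is $\Hf$-null. Letting $\gamma\to\sigma_-$ along a sequence proves the first assertion.

For the second, fix $\gamma$ and a closed rectangle $S\subseteq R_{3\delta}$. List the boxes $Q_1,Q_2,\dots$ of $\mathcal Q_m$ in nondecreasing order of time. Let $A_i$ be the event that $Q_i$ is the first box which meets $Z\cap S$. These events are disjoint, and $A_i$ is measurable at the final time of $Q_i$. By Proposition \ref{light},
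\[\PP\Big(\Omega_0\cap\bigcup_i\big(A_i\cap\{Q_i\text{ is light}\}\big)\Big)\leq2r_{2m}+\exp(-cm^{1-\alpha^2}),\]
which tends to $0$. If $\Omega_0$ occurs and $S$ meets $Z$ but not $\supp\eta$, then the event on the left occurs for all large $m$. By Fatou's lemma this has probability zero. We conclude by letting $S$ run through the rectangles with rational vertices.
\end{proof}

\subsection{The general case}\label{general}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first Hypothesis \ref{hyp loc}. Combine Propositions \ref{upper}, \ref{lowerdens} and \ref{RT}, and let $\delta\to0$ along a sequence. Almost surely on $\Omega_0$, for all Borel sets $A\subseteq(0,1)^2$,
\begin{equation}\label{twosided}
\sigma_-\Hf(A\cap Z)\leq\eta(A)\leq\sigma_+\Hf(A\cap Z).
\end{equation}
In particular $\Hf$-null sets are $\eta$-null. So in $(0,1)^2$ we also have
\begin{equation}\label{twosided2}
\sigma_-\leq\Theta\leq\sigma_+\quad\eta\text{-a.e.},\qquad\supp\eta=Z .
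\end{equation}

Now assume Hypothesis \ref{hyp main}. Fix a box $Q=Q(z,\ell)\subseteq O$, numbers $0<\sigma_-<\sigma_+$ and $K>0$, and a sign $\iota\in\{-1,1\}$. We claim that \eqref{twosided} and \eqref{twosided2} hold in the interior of $Q$, almost surely on the event
\begin{equation}\label{event}
\Big\{\sigma_-<\iota\sigma<\sigma_+\text{ on }Q,\quad\max_Qu<K,\quad\int_Qb^2\,dz<K\Big\}.
\end{equation}

Replacing $(\sigma,W)$ by $(\iota\sigma,\iota W)$ we may take $\iota=1$. Let $S(s,y)=(t+\ell^2s,x+\ell y)$. Replace $u$, $b$, $\sigma$, $\eta$ and $W$ by
\[\ell^{-1/2}u\circ S,\qquad\ell^{3/2}b\circ S,\qquad\sigma\circ S,\qquad\ell^{-3/2}\eta(S\,\cdot),\qquad\ell^{-3/2}W(S\,\cdot),\]
and rescale the filtration accordingly. This preserves the equation and the event \eqref{event}. It also preserves the claim, because $\varphi(\ell r)/\varphi(r)\to\ell^{3/2}$ as $r\to0$. So we may take $Q=R$.

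Let $\tau$ be the first time $t\in[0,1]$ at which one of the following happens:
\[\max_xu(t,x)\geq K,\qquad\int_0^t\!\!\int_0^1b^2\,dz\geq K,\qquad\sigma(t,x)\notin(\sigma_-,\sigma_+)\text{ for some }x .\]
Put $\tau=1$ if there is no such time. This is a stopping time, and $\tau=1$ on the event \eqref{event}. Define
\[\sigma'=\min\{\max\{\sigma,\sigma_-\},\sigma_+\},\qquad dW'=dW+\one_{\{t\leq\tau\}}\frac b{\sigma'}\,dz .\]
The squared $L^2$ norm of the added drift is at most $K/\sigma_-^2$. By Girsanov's theorem $W'$ is a white noise under an equivalent probability. Let $V$ be constructed from $\sigma'$ and $W'$ as in Section \ref{prelim}. If $\psi\in C_c^\infty((0,s)\times(0,1))$, then almost surely on $\{\tau\geq s\}$
\[\int b\psi\,dz+\int\sigma\psi\,dW=\int\sigma'\psi\,dW'=\int VL^*\psi\,dz .\]
Taking rational $s$ and countable dense families of test functions, we get $L(u-V)=\eta$ in $(0,\tau)\times(0,1)$ almost surely. Thus Hypothesis \ref{hyp loc} holds under the new probability, and the claim follows.

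Almost surely the claim holds for both signs and all rational $z$, $\ell$, $\sigma_\pm$ and $K$ at once. Fix such an outcome and $\eps>0$. Since $\sigma$ is continuous, $O_*$ is covered by the interiors of rational boxes for which \eqref{event} occurs with $\sigma_+\leq(1+\eps)\sigma_-$. Statement (iii) follows from \eqref{twosided2}, and so does (ii) on letting $\eps\to0$.

Split a Borel set $A\subseteq O_*$ into countably many Borel pieces, each in the interior of one of these boxes. By \eqref{twosided},
\[\frac1{1+\eps}\int_{A\cap Z}|\sigma|\,d\Hf\leq\eta(A)\leq(1+\eps)\int_{A\cap Z}|\sigma|\,d\Hf .\]
Letting $\eps\to0$ gives (i).
\end{proof}

\section{Examples}\label{examples}

In this section $I=(0,1)$, the boundary conditions are homogeneous Dirichlet conditions, and $f,g:\R\to\R$ are Lipschitz functions.

\subsection{One wall}

Consider
\[\partial_tu=\tfrac12\partial_x^2u+f(u)+g(u)\dot W+\eta,\]
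with a nonnegative continuous initial datum which vanishes at $0$ and $1$. This problem has a unique solution (see \cite{NP92}, \cite{DP93} and \cite{XZ09}), and the solution satisfies Hypothesis \ref{hyp main}. If $g(0)\neq0$, then $Z\subseteq O_*$. So almost surely $\supp\eta=Z$ and
\[\eta(A)=|g(0)|\,\Hf(A\cap Z)\qquad\text{for every Borel set }A\subseteq O .\]
The rule which produces $\eta$ from $Z$ depends on the data only through $|g(0)|$.

For $f=0$ and $g=1$, the mass of $\eta$ on $(0,t]\times(0,1)$ is infinite for every $t>0$ (see \cite{Zam04}). In this case $Z$ has finite $\Hf$-measure in every compact subset of $O$, and infinite $\Hf$-measure in every strip $(0,t]\times(0,1)$.

\subsection{Two walls}

Let $h_1<h_2$ be continuous deterministic functions with $Lh_i\in L^2_{\rm loc}(O)$. Let $u$ be a continuous adapted solution of
\[\partial_tu=\tfrac12\partial_x^2u+f(u)+g(u)\dot W+\eta_1-\eta_2,\qquad h_1\leq u\leq h_2,\]
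where the Radon measure $\eta_i\geq0$ is carried by $Z_i=\{u=h_i\}$ (see \cite{ZY11}). Assume that $g$ has no zeros.

Off $Z_2$, the function $u-h_1$ solves \eqref{eq} with $b=f(u)-Lh_1$ and $\sigma=g(u)$. In the proof of Theorem \ref{main}, add the condition $Q\cap Z_2=\emptyset$ to the event \eqref{event}, and stop also at the first time at which $u$ touches $h_2$ in $Q$. Since $Z_1$ and $Z_2$ are disjoint and closed, the resulting boxes cover $Z_1$, and the rest of the proof is unchanged. The same argument applies to $h_2-u$. Hence, almost surely,
\[\eta_i(A)=\int_{A\cap Z_i}|g(h_i)|\,d\Hf\qquad\text{for every Borel set }A\subseteq O\text{ and }i=1,2 .\]

\end{document}
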